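\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\For}{\mathcal{F}}
\newcommand{\ka}{\mathfrak{a}}
\DeclareMathOperator{\src}{src}
\DeclareMathOperator{\tr}{tr}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}

\title{Rotor-Router Aggregation.\\ Initial Rotors and Boundary Fluctuations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In rotor-router aggregation, $n$ particles leave the origin of $\Z^d$ one after the other and follow rotating arrows until they find an empty site. The cluster they form is strikingly round. Levine and Peres proved that, for any initial arrows, its boundary is within $O(\log n)$ of a sphere, and asked whether the distance is in fact bounded. We show that in this generality the answer is no. In every dimension $d\ge2$, some initial configuration produces fluctuations of order $\log n$ for all large $n$, so their theorem is sharp. Independent uniform arrows produce fluctuations of order at least $\log\log n$, almost surely. When the arrows form a uniform spanning forest, we prove that the exact order is $\log\log n$, while the average fluctuation along the boundary stays bounded.
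\end{abstract}

\section{Introduction}

This paper deals with particles that walk on $\Z^d$, $d\ge 2$, guided by arrows which turn at each visit. We study the shape they form when they all start from one site. The letters $c$ and $C$ denote positive constants which depend only on $d$ and may change from line to line. The same goes for the constants in $O(\cdot)$.

\subsection{The framework}

Put many identical particles on one site and apply a local rule until nothing moves. Simulations of such systems often end in a very regular shape, and the difficulty is to prove it. Perrot and R\'emila did so for the Kadanoff sand pile, first with parameter $3$ \cite{PR13} and then with any parameter \cite{PR17}: past the first $O(\log N)$ columns, the fixed point reached from $N$ grains is made of waves. One of their tools is an almost linear relation satisfied by the shot vector, which counts the firings of each column. In \cite{PR13} they name the rotor-router among the systems whose observed regularities still call for proofs.

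Rotor walks appear in \cite{PDDK}. Propp used them to build a deterministic version of internal diffusion limited aggregation (IDLA), the model in which random walkers start at the origin and settle on the first empty site (see \cite{Kleber}). An IDLA cluster of radius $r$ differs from a ball by $O(\log r)$ in the plane and by $O(\sqrt{\log r})$ in higher dimension \cite{AG,JLS}. Simulated rotor-router clusters are much rounder, and the data suggest that their deviation from a ball may be bounded \cite{FL,JLS}. For any initial arrows, an almost linear relation on the shot vector again confines the irregularities to a layer of logarithmic width \cite{LP09,LP17}. We ask whether this layer is really there.

\subsection{Definitions and previous results}

Let $\Dir=\{\pm e_1,\dots,\pm e_d\}$ and $q=2d$. We fix a cyclic permutation $J$ of $\Dir$, the \emph{mechanism}. In the plane, the usual choice is a quarter turn.

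\begin{definition}
A \emph{configuration} is a map $\rho:\Z^d\to\Dir$, and $\rho(x)$ is the \emph{rotor} at $x$. Particles start at the origin, one at a time. A particle on an empty site settles there. A particle on an occupied site $x$ replaces the rotor $f$ at $x$ by $Jf$ and moves to $x+Jf$. After $n$ particles, $A_n$ is the set of occupied sites, and the \emph{odometer} (or shot vector) $u(x)$ is the total number of exits from $x$.
\end{definition}

We write $B(x,a)$ for the open Euclidean ball, or for its set of lattice points. The radius $r$ is always defined by $\operatorname{vol}B(0,r)=n$. The \emph{fluctuation} is
$$F_n=\inf\{F\ge0 \;:\; B(0,r-F)\cap\Z^d\subseteq A_n\subseteq B(0,r+F)\}.$$
Levine and Peres proved that the limit shape is a ball \cite{LP08}, then obtained a logarithmic inner bound \cite{LP09}, and finally showed that
\begin{equation}\label{eq:LP}
F_n\le C\log n\quad\text{for every initial configuration and every } n\ge2
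\end{equation}
\cite[Theorem 4.1]{LP17}. Whether these fluctuations are $O(1)$ is one of the open questions put forward in \cite{LP17}. We know of no published lower bound that grows with $n$, and of no published improvement of \eqref{eq:LP} for a particular configuration on $\Z^d$. Planar clusters with random initial rotors were simulated in \cite{DF}. Simulations of a variant with randomized stacks of rotors suggest a growth in $\log\log n$ \cite{FL}.

A configuration is \emph{acyclic} on a set $\Lambda$ if its arrows form no directed cycle inside $\Lambda$. For finite $\Lambda$, let $\For(\Lambda)$ be the set of acyclic maps $\Lambda\to\Dir$. As $k\to\infty$, the uniform measure on $\For([-k,k]^d)$ converges to the oriented wired uniform spanning forest \cite{Pem,BLPS}, which we call the \emph{uniform forest}. In the plane it is the uniform spanning tree, oriented toward infinity. It is the natural equilibrium law for rotor walks \cite{HLMPPW,Chan}.

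\subsection{Our contribution}

The following results hold for every $d\ge2$ and every mechanism. The first one shows that \eqref{eq:LP} is sharp. In particular, for $d\ge3$ the deterministic model can be less round than IDLA.

\begin{theorem}\label{thm:worst}
There is an initial configuration for which $F_n\ge c\log n$ for all large $n$. It can be obtained from any given configuration by changing the rotors on a set of density zero.
\end{theorem}

Unbounded fluctuations are also the typical behavior.

\begin{theorem}\label{thm:random}
Let the initial rotors be independent and uniform, or let them form a uniform forest. Almost surely, $F_n\ge c\log\log n$ for all large $n$.
\end{theorem}

For the uniform forest this is the exact order, and large deviations from the ball are very rare.

\begin{theorem}\label{thm:forest}
Let the initial rotors form a uniform forest.
\begin{enumerate}
\item[(a)] Almost surely, $F_n\le C\log\log n$ for all large $n$.
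\item[(b)] If $|x|\le r-C$, then $\P(x\notin A_n)\le\exp(-e^{c(r-|x|)})$.
\item[(c)] The expected number of sites in the symmetric difference of $A_n$ and $B(0,r)$ is at most $Cr^{d-1}$.
\end{enumerate}
\end{theorem}

These theorems do not decide the case where all rotors are initially parallel, which is the one most often simulated. For independent rotors we prove only the lower bound.

Section \ref{s:odo} sets up the linear relation. Its error term at a site is the displacement caused by the last, incomplete turn of the rotor. In Section \ref{s:pump} we build a pattern, the \emph{pump}, in which these displacements cooperate on many scales. Choosing rotors so that rounding errors add up is the idea behind the discrepancy lower bounds of \cite{CS,DF}. There one may also place the particles freely, which forces the incomplete turns. Here one may not, and we obtain incomplete turns from an arithmetic obstruction. We detect their effect with a Poisson kernel, as is done for IDLA in \cite{JLS}.

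In Section \ref{s:forest} we show that the displacements cancel for the uniform forest. The input is that routing particles permutes the acyclic configurations \cite{PDDK,HLMPPW}. We then add up the gains over all scales, in the spirit of the Lipschitz estimates of homogenization theory \cite{AL}.

\section{Odometers}\label{s:odo}

We first extend the odometer to arbitrary integer functions and write the linear relation. We then recall the comparison principle and some potential theory. The material of this section is essentially known \cite{FL,HLMPPW,LP09}.

\subsection{A linear relation}

Fix $\rho$ and let $w:\Z^d\to\Z$. Let $N_w(x,e)$ be the number of $k$ with $0<k\le w(x)$ and $J^k\rho(x)=e$. When $w(x)<0$, it is minus the number of such $k$ with $w(x)<k\le0$. The \emph{final rotors} and the \emph{source} of $w$ are
$$\tau_w(x)=J^{w(x)}\rho(x),\qquad \src w(x)=w(x)-\sum_{e\in\Dir}N_w(x-e,e).$$
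The source counts exits minus entries, so $\src u=n\delta_0-1_{A_n}$. Let $\Delta f(x)=\sum_e(f(x+e)-f(x))$, and let $\Delta_1f(x)=f(x+e_1)-2f(x)+f(x-e_1)$. For an integer function $z$ we have $\src(w+qz)=\src w-\Delta z$.

Put $v=w/q$ and $\eta(x,e)=N_w(x,e)-v(x)$. Then $|\eta|\le1$ and $\sum_e\eta(x,e)=0$, and $\eta(x,\cdot)$ vanishes when $q$ divides $w(x)$. By definition,
\begin{equation}\label{eq:lin}
\Delta v(x)=-\src w(x)-\sum_e\eta(x-e,e).
\end{equation}
If $w$ or $\varphi$ has finite support, summation by parts gives
\begin{equation}\label{eq:test}
\sum v\,\Delta\varphi=-\sum\varphi\,\src w-\langle\eta,\varphi\rangle,
\qquad
\langle\eta,\varphi\rangle=\sum_{x,e}\eta(x,e)\big(\varphi(x+e)-\varphi(x)\big).
\end{equation}
Since the directions sum to zero, there is a map $g:\Dir\to\Z^d$ with $g(Jf)-g(f)=Jf$ for all $f$. The \emph{displacement} at $x$ is
\begin{equation}\label{eq:theta}
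\theta(x)=\sum_e\eta(x,e)\,e=g(\tau_w(x))-g(\rho(x)).
\end{equation}
The contribution of $x$ to $\langle\eta,\varphi\rangle$ is $\theta(x)\cdot\nabla\varphi(x)$, up to an error of the order of the second derivatives of $\varphi$ near $x$. For a function defined only on the lattice, derivatives are forward differences.

\subsection{Comparison and acyclic configurations}

The \emph{outer boundary} of $\Lambda$ is the set of sites outside $\Lambda$ with a neighbor in $\Lambda$.

\begin{lemma}\label{lem:comp}
Let $\Lambda$ be finite. Assume that $\tau_w$ is acyclic on $\Lambda$, that $\src w\le\src w'$ on $\Lambda$, and that $w\le w'$ on the outer boundary of $\Lambda$. Then $w\le w'$ on $\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $S=\{x\in\Lambda:w(x)>w'(x)\}$ is not empty. The sum of $\src w-\src w'$ over $S$ equals the sum of $N_w-N_{w'}$ over the edges leaving $S$, minus the same sum over the edges entering $S$. The terms of the first sum are nonnegative and those of the second are nonpositive. By acyclicity, some $x\in S$ has $x+\tau_w(x)\notin S$, and this edge contributes at least $1$. The total is positive, a contradiction.
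\end{proof}

The configuration $\tau_u$ is acyclic on $\{u>0\}$. Indeed, on a cycle of last exits, consider the latest one. That particle arrives at the next site of the cycle, which is occupied, and so leaves it even later.

\begin{lemma}\label{lem:bij}
Let $\Lambda$ be finite and $\sigma:\Lambda\to\Z$. There is a unique $w$, vanishing outside $\Lambda$, such that $\src w=\sigma$ on $\Lambda$ and $\tau_w$ is acyclic on $\Lambda$. The map $T_\sigma:\rho\mapsto\tau_w$ is a bijection of $\For(\Lambda)$.
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:comp}. The solution of $-\Delta z=1$ on $\Lambda$ that vanishes outside is rational. A multiple of it is an integer function $z$ with $\sigma-\Delta z\ge1$ on $\Lambda$. Put $\sigma-\Delta z$ particles on $\Lambda$ and let each walk until it leaves $\Lambda$. The number of exits $w'$ is positive on $\Lambda$, and $\tau_{w'}$ is acyclic by the argument above. Then $w=w'-qz$ is a solution.

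If $\rho$ is acyclic, then $-w$ is the solution for the initial rotors $\tau_w$ and the source $-\sigma$, and its final rotors are $\rho$. Hence $T_{-\sigma}$ is the inverse of $T_\sigma$.
\end{proof}

We call $w$ the \emph{odometer of $\Lambda$ with source $\sigma$}. It may take negative values.

\subsection{Discrete potential theory}

There is a function $\ka$ on $\Z^d$, invariant under the symmetries of the lattice, such that
\begin{equation}\label{eq:green}
\Delta\ka=\delta_0,\qquad \ka(x)=\Gamma(|x|)+O(|x|^{-d}),\qquad \Gamma'(a)=\frac{1}{d\,\beta_d\,a^{d-1}},
\end{equation}
where $\beta_d$ is the volume of the unit ball \cite[Chapter 4]{LL}. For $d\ge3$, $\ka$ is negative and $\Gamma(\infty)=0$. It follows from \eqref{eq:green} that the first and second differences of $\ka$ are $O((1+|x|)^{1-d})$ and $O((1+|x|)^{-d})$.

Next, assume that $|\Delta f|\le C$ on $B(x,4\ell)$, with $\ell$ large. Then, on $B(x,\ell)$,
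\begin{equation}\label{eq:reg}
|\nabla f|\le C\Big(\ell+\frac1\ell\sup_{B(x,4\ell)}|f|\Big),
\qquad\text{and}\qquad
f\le C\big(f(x)+\ell^2\big)\ \text{ if } f\ge0 .
\end{equation}
To see this, subtract from $f$ the function $\sum_{y\in B(x,4\ell)}(\ka(\cdot-y)-\Gamma(\ell))\Delta f(y)$, which is $O(\ell^2)$ and has gradient $O(\ell)$. What remains is harmonic, and the difference estimate and Harnack inequality \cite[Section 6.3]{LL} apply to it. By \eqref{eq:lin}, both bounds apply to $u/q$ in balls that avoid the origin.

\section{Pumps}\label{s:pump}

This section proves Theorems \ref{thm:worst} and \ref{thm:random}. We show that many rotors make an incomplete last turn (subsection \ref{ss:turns}), and we choose the initial rotors so that all incomplete turns push the boundary the same way (subsection \ref{ss:pump}). Throughout the section $v=u/q$, and $\eta$ and $\theta$ are those of $u$.

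\subsection{Incomplete turns}\label{ss:turns}

As $f$ runs through the cycle, each coordinate of $g(f)$ goes up once and down once. The values of $g$ are therefore vertices of a unit cube.

One of these vertices is taken only once. This is clear if $g$ is injective. Otherwise, take $f$ and $0<k<q$ with $g(J^kf)=g(f)$ and $k$ minimal, and let $f_0=Jf$. The steps $Jf,\dots,J^kf$ sum to zero, so they include $-f_0$. Outside this stretch of the cycle, $g$ differs from $g(f_0)$ in the coordinate along $f_0$. Inside it, the value $g(f_0)$ is not repeated, by minimality of $k$.

Fix $f_0$ such that the value $g(f_0)$ is taken once. Let $\omega_0$ be the unit vector pointing from $g(f_0)$ to the opposite vertex of the cube. For every unit vector $z$ with $|z-\omega_0|\le1/(2\sqrt d)$,
\begin{equation}\label{eq:vertex}
\big(g(f)-g(f_0)\big)\cdot z\ge \frac1{2\sqrt d}\qquad\text{for all } f\ne f_0 .
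\end{equation}
Let $\Omega$ be the set of unit vectors $\omega$ with $|\omega-\omega_0|\le1/(4\sqrt d)$. For $\omega\in\Omega$, the number $(\omega\cdot e_1)^2$ lies between $9/(16d)$ and $25/32$, so it stays away from the integers. The next lemma rests on this fact.

\begin{lemma}\label{lem:turns}
For every $\kappa\in(0,1/4)$ there is $\delta>0$ with the following property, for any initial configuration. Let $\omega\in\Omega$ and $\xi=\lfloor r\rfloor\omega$, and let $(F_n+1)/\delta\le t\le\delta r$. Then at least $\delta t^d$ sites $y$ of $B_t=B(\xi-t\omega,\kappa t)$ are such that $q$ does not divide $u(y)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of examples in which $(F_n+1)/t\to0$, $t/r\to0$, $\omega\to\bar\omega$, and $v$ is an integer at all but $o(t^d)$ sites of $B_t$.

\emph{The profile.} The function $v$ is nonnegative and vanishes at a site within distance $F_n+C$ of $\xi$. By \eqref{eq:reg}, the functions $z\mapsto v(\xi+tz)/t^2$ are bounded and Lipschitz on compact sets, uniformly along the sequence. A subsequence converges locally uniformly to a function $U$ on $\mathbb R^d$, which vanishes where $z\cdot\bar\omega>0$.

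Apply \eqref{eq:test} to $\varphi(y)=\chi((y-\xi)/t)$, with $\chi$ smooth and compactly supported, and divide by $t^d$. As $\langle\eta,\varphi\rangle=O(t^{d-1})$, the Laplacian of $U$ is the indicator of $\{z\cdot\bar\omega<0\}$. Hence $U-\frac12\min(z\cdot\bar\omega,0)^2$ is harmonic. It vanishes on a half-space, so it vanishes everywhere. Therefore
$$W(y)=v(y)-\tfrac12\big((y-\xi)\cdot\omega\big)^2$$
is $o(t^2)$, uniformly on $B_t$.

\emph{The obstruction.} The ball $B_t$ is contained in $A_n$. By \eqref{eq:lin}, $\Delta W(y)=-\sum_e\eta(y-e,e)$ on $B_t$. This is bounded, and it is zero at all but $o(t^d)$ sites. Applying \eqref{eq:reg} with $\ell=\varepsilon t$, for arbitrarily small $\varepsilon$, gives $|\nabla W|=o(t)$ on the concentric ball of radius $0.9\kappa t$.

Let $\chi$ be a smooth cutoff at scale $t$, equal to $1$ on the concentric ball of radius $\kappa t/2$ and supported in the one of radius $0.8\kappa t$. Then $\Delta(\chi W)=\chi\Delta W+o(1)$. The Fourier symbol of $\Delta_1$ is at most that of $\Delta$ in absolute value, so
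$$\sum\big(\Delta_1(\chi W)\big)^2\le\sum\big(\Delta(\chi W)\big)^2=o(t^d).$$
Inside the ball where $\chi=1$ we have $\Delta_1W=\Delta_1v-(\omega\cdot e_1)^2$, and $\Delta_1v$ is an integer at all but $o(t^d)$ sites. The left side is thus at least a constant times $t^d$, a contradiction.
\end{proof}

\subsection{Construction of a pump}\label{ss:pump}

Let $\omega\in\Omega$, let $\xi$ be a positive multiple of $\omega$, let $P$ be large, and put $D=\sqrt P$. For $D\le a\le P$, consider the function
$$h_a(z)=\frac{\omega\cdot(\xi+a\omega-z)}{|\xi+a\omega-z|^d},$$
which is harmonic in $\mathbb R^d$ away from its pole. We write $h=h_D$ and $m(y)=|y-\xi|+D$.

On the half-space $H=\{y:\omega\cdot(y-\xi)\le D/2\}$ and within distance $\sqrt d$ of it, the distance to the pole of $h_a$ is comparable to $|y-\xi|+a$. The derivatives of $h_a$ of order $k$ are therefore $O((|y-\xi|+a)^{1-d-k})$ there. If $\nu$ is the unit vector from $y$ to the pole of $h$, then
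\begin{equation}\label{eq:gradh}
\nabla h(y)=\frac{d\,(\omega\cdot\nu)\,\nu-\omega}{|\xi+D\omega-y|^d}.
\end{equation}
The numerator has norm at least $1$, so $|\nabla h|\ge c\,m^{-d}$ on $H$. Say that $f\in\Dir$ \emph{descends} at $y$ if $h(y+f)<h(y)$. As $P$ is large, some direction descends at each site of $H$.

\begin{definition}
The \emph{$(\xi,P)$-pump} is the following pattern on the box $Q=\{y\in\Z^d:|y-\xi|_\infty\le P\}$. At $y\in Q\cap H$, the rotor minimizes $g(f)\cdot\nabla h(y)$ among the descending directions $f$, ties being broken in a fixed way. On the rest of $Q$, all rotors equal one direction $f$ with $f\cdot\omega>0$.
\end{definition}

The pump is acyclic. Indeed $h$ decreases along its arrows in $H$, and outside $H$ its arrows move away from $H$.

\begin{lemma}\label{lem:sign}
There is a constant $\kappa\in(0,1/4)$ such that, if $\rho$ contains the $(\xi,P)$-pump:
\begin{itemize}
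\item $\theta(y)\cdot\nabla h(y)\ge-C\,m(y)^{-d-1}$ for all $y\in Q\cap H$;
\item $\theta(y)\cdot\nabla h(y)\ge c\,t^{-d}$ if $D\le t\le P/2$, $y\in B(\xi-t\omega,\kappa t)$ and $q$ does not divide $u(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f^*$ minimize $g(f)\cdot\nabla h(y)$ over all of $\Dir$, and let $f'$ be the first descending direction in the list $f^*,J^{-1}f^*,J^{-2}f^*,\dots$ Then $g(f^*)-g(f')$ is a sum of fewer than $q$ directions that do not descend. Each of them has scalar product at least $-Cm^{-d-1}$ with $\nabla h(y)$. Hence
\begin{equation}\label{eq:nearmin}
g(\rho(y))\cdot\nabla h(y)\le g(f')\cdot\nabla h(y)\le\min_f g(f)\cdot\nabla h(y)+Cm^{-d-1}.
\end{equation}
With \eqref{eq:theta}, this is the first item.

By \eqref{eq:gradh}, if $\kappa$ is small, the direction of $\nabla h$ on $B(\xi-t\omega,\kappa t)$ is within $1/(4\sqrt d)$ of $\omega$. By \eqref{eq:vertex}, we then have $(g(f)-g(f_0))\cdot\nabla h\ge ct^{-d}$ on this ball for all $f\ne f_0$. So \eqref{eq:nearmin} forces $\rho(y)=f_0$. If $q$ does not divide $u(y)$, then $\tau_u(y)\ne f_0$, and the second item follows.
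\end{proof}

\subsection{From pumps to fluctuations}

\begin{proposition}\label{prop:pump}
Let $\omega\in\Omega$, $\xi=\lfloor r\rfloor\omega$ and $C\le P\le\sqrt r$. If $\rho$ contains the $(\xi,P)$-pump, then $F_n\ge c\log P$, whatever the other rotors are.
\end{proposition}

\begin{proof}
Write $F=F_n$ and $A=A_n$. We may assume $F\le\log P$. Then $B(0,r+F+\sqrt d)\subseteq H$. We apply \eqref{eq:test} to $\varphi=h_D-h_P$:
\begin{equation}\label{eq:moment}
\langle\eta,\varphi\rangle=\Big(\sum_{A}\varphi-n\varphi(0)\Big)-\sum v\,\Delta\varphi .
\end{equation}
We estimate the three terms, using repeatedly that $\sum_ym(y)^{-d-1}=O(1)$.

\emph{The last term is $O(1)$.} Since $\varphi$ is harmonic in the continuum, $|\Delta\varphi|\le Cm^{-d-3}$ on $A$. The function $v$ vanishes at a site within distance $D$ of $\xi$, so \eqref{eq:reg} gives $v\le Cm^2$ where $m\le r/10$. These sites contribute $O(1)$. Applying \eqref{eq:test} to $|y|^2$ gives $\sum v\le Cr^{d+2}$, so the other sites contribute $O(1/r)$.

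\emph{The middle term is $O(F+1)$.} Let $a\in\{D,P\}$, and let $\hat A$ be the union of the unit cubes centered on $A$. The midpoint rule gives $\sum_Ah_a=\int_{\hat A}h_a+O(1)$, and the mean value property gives $nh_a(0)=\int_{B(0,r)}h_a$. The symmetric difference of $\hat A$ and $B(0,r)$ lies in the shell $\big||z|-r\big|\le F+\sqrt d$. On this shell $h_a$ is positive. Its integral over the shell is the volume of the shell times $h_a(0)\le Cr^{1-d}$, which is $O(F+1)$.

\emph{The left side.} Up to $O(1)$, it equals $\sum_A\theta\cdot\nabla\varphi$. On $A\setminus Q$ we have $|\nabla\varphi(y)|\le CP|y-\xi|^{-d-1}$, and on $A\cap Q$ we have $|\nabla h_P|\le CP^{-d}$. Both bounds sum to $O(1)$. Hence \eqref{eq:moment} gives
$$\sum_{A\cap Q}\theta\cdot\nabla h\le C(F+1).$$

Now consider the disjoint balls $B(\xi-t\omega,\kappa t)$ for $t=D,2D,4D,\dots$ up to $P/2$. There are at least $c\log P$ of them, and Lemma \ref{lem:turns} applies to each because $P$ is large. By Lemma \ref{lem:sign}, the sites with an incomplete turn in one ball contribute at least $c$ to the sum, and all remaining sites together contribute at least $-C$. Thus $c\log P-C\le C(F+1)$.
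\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:worst}]
For each large integer $R$ in turn, we place a $(\xi_R,P)$-pump with $\xi_R\in R\Omega$ and $P=R^{1/4}$, disjoint from the previous ones. Only $O(P)$ previous pumps are close enough to the sphere of radius $R$ to interfere, and each excludes a part of $R\Omega$ of area $O(P^{d-1})$. Since $P^d=o(R^{d-1})$, there is room. The pumps cover $O(R^{1+d/4})=o(R^d)$ sites of $B(0,R)$. Proposition \ref{prop:pump}, applied with $R=\lfloor r\rfloor$, concludes.
\end{proof}

For the uniform forest we need to know that any acyclic pattern can occur. If $Q$ is a box with all sides at least $3$, let $Q^\circ$ be $Q$ without its outer layer of sites.

\begin{lemma}\label{lem:box}
Let $\rho$ be a uniform forest.
\begin{enumerate}
\item[(a)] Given the rotors outside $Q$, each element of $\For(Q^\circ)$ appears on $Q^\circ$ with probability at least $q^{-|Q|}$.
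\item[(b)] Each element of $\For(Q)$ appears on $Q$ with probability at most $q^{|Q\setminus Q^\circ|}/|\For(Q)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds pass to weak limits, so we may take $\rho$ uniform in $\For(\Lambda)$ for a finite $\Lambda\supseteq Q$. Given the rotors outside $Q$, the rotors in $Q$ are uniform among the acyclic completions.

Take one completion, and follow its arrows from a site of $Q$ until they leave $\Lambda$. Let $z$ be the last site of $Q$ on this path. Keep the rotor at $z$, direct the rest of the outer layer toward $z$ along a spanning tree of that layer, and put any element of $\For(Q^\circ)$ on $Q^\circ$. Every path that enters $Q$ now reaches $z$ and then leaves $\Lambda$, so this is again an acyclic completion.

There are at most $q^{|Q|}$ completions, which gives (a). There are at least $|\For(Q^\circ)|\ge q^{-|Q\setminus Q^\circ|}|\For(Q)|$ of them, which gives (b).
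\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
For a large integer $R$, let $P=(\log R)^{1/(d+1)}$. Choose at least $\sqrt R$ points $\xi\in R\Omega$ such that the boxes of the $(\xi,P)$-pumps, enlarged by one layer, are disjoint. Given the rotors outside one enlarged box, the pump appears in it with probability at least $e^{-CP^d}\ge R^{-1/4}$. This is immediate for independent rotors, and it is Lemma \ref{lem:box}(a) for the uniform forest.

The probability that none of these pumps appears is at most $\exp(-R^{1/4})$, which is summable in $R$. We conclude by the Borel--Cantelli lemma and Proposition \ref{prop:pump}.
\end{proof}

\section{Spanning forests}\label{s:forest}

This section proves Theorem \ref{thm:forest}, and $\rho$ is now a uniform forest. We show that displacements cancel in most cubes, whatever enters them from outside (subsection \ref{ss:good}). This controls the odometer of a ball (subsection \ref{ss:ball}), with which we compare $u$ (subsection \ref{ss:shape}).

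\subsection{Good cubes}\label{ss:good}

Let $Q$ be a cube of side $L$. An element of $\For(Q)$ is \emph{balanced} if, for each direction, the number of rotors pointing in that direction differs from $L^d/q$ by at most $L^{d-1/4}$. A source $\sigma$ on $Q$ is \emph{admissible} if $\sigma=-1$ on $Q^\circ$ and $|\sigma+1|\le\exp(L^{1/4})$ on $Q\setminus Q^\circ$.

\begin{definition}
The cube $Q$ is \emph{good} if $\rho|_Q$ is balanced and $T_\sigma(\rho|_Q)$ is balanced for every admissible $\sigma$.
\end{definition}

\begin{lemma}\label{lem:good}
For large $L$, a cube of side $L$ fails to be good with probability at most $\exp(-L^{5/4})$.
\end{lemma}

\begin{proof}
Let $X$ be the number of rotors equal to $e_1$ in a uniform element of $\For(Q)$, and let $|\gamma|\le1$. By the matrix-tree theorem, $|\For(Q)|\,\E e^{2\gamma X}$ is the determinant of the Dirichlet Laplacian of $Q$ in which the direction $e_1$ has weight $e^{2\gamma}$ and the others have weight $1$. Conjugating by the diagonal matrix with entries $e^{\gamma x\cdot e_1}$ turns this matrix into the positive definite matrix $-\Delta-a\Delta_1+a^2$, where $a=e^\gamma-1$.

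Let $G=(-\Delta)^{-1}$ on $Q$. By symmetry of the cube, $\tr(-G\Delta_1)=L^d/d$. The eigenvalues of $-\Delta$ are at least $c|k|^2/L^2$, for $k\in\{1,\dots,L\}^d$, so $\tr G\le CL^d\log L$. Using $1+x\le e^x$ on the eigenvalues,
$$\E e^{2\gamma X}=\det\big(I+G(-a\Delta_1+a^2)\big)\le\exp\Big(\frac{2\gamma L^d}{q}+C\gamma^2L^d\log L\Big).$$
Take $\gamma=\pm cL^{-1/4}/\log L$ in Markov's inequality. The same holds for every direction, so the proportion of unbalanced elements in $\For(Q)$ is at most $\exp(-cL^{d-1/2}/\log L)$.

Each $T_\sigma$ is a bijection by Lemma \ref{lem:bij}, and there are at most $\exp(CL^{d-3/4})$ admissible sources. By Lemma \ref{lem:box}(b), the probability that $Q$ is not good is at most
$$\exp\big(CL^{d-1}+CL^{d-3/4}-cL^{d-1/2}/\log L\big).\qedhere$$
\end{proof}

\subsection{The odometer of a ball}\label{ss:ball}

From now on $r$ is large. Put
$$V(x)=\frac{|x|^2-r^2}{q}-n\big(\ka(x)-\Gamma(r)\big),\qquad \Phi(a)=\frac{a^2-r^2}{q}-n\big(\Gamma(a)-\Gamma(r)\big).$$
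Then $\Delta V=1-n\delta_0$ and $V(x)=\Phi(|x|)+O(r^d/|x|^d)$. Moreover $\Phi(r)=\Phi'(r)=0$ and $\Phi''(a)=(1+(d-1)r^d/a^d)/d$. So $\Phi(a)\ge(a-r)^2/q$ for all $a$, and $\Phi(a)\le C(a-r)^2$ for $a\ge r/2$. It follows that, for $|x|\le2r+1$,
\begin{equation}\label{eq:V}
c\,(r-|x|)^2-C\le V(x)\le C\big(1+\big|r-|x|\big|\big)^{d+1}.
\end{equation}
For the lower bound when $|x|\le r/2$, note that $\Phi(|x|)\ge cr^d|x|^{2-d}$ absorbs the error term if $|x|\ge C$, and that $V(x)/r^2\to\infty$ for bounded $x$.

Let $0\le K\le r$, $s=r+K$ and $\Lambda=B(0,s)$. Let $w$ be the odometer of $\Lambda$ with source $n\delta_0-1$, and let $\eta$ and $\theta$ be those of $w$. We define the \emph{error} and the \emph{depth} by
$$E(x)=\frac{w(x)}q-V(x)+\Phi(s),\qquad t(x)=s+2-|x|.$$
By \eqref{eq:lin}, $\Delta E(x)=-\sum_e\eta(x-e,e)$ on $\Lambda$. On the outer boundary of $\Lambda$ we have $|E|\le C_0(K+1)$, for a constant $C_0$. We write $\|Y\|_p=(\E|Y|^p)^{1/p}$.

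\begin{proposition}\label{prop:error}
If $p\ge\max(2,K)$, then $\|E(x)\|_p\le C\big(K+1+t(x)\log p\big)$ for all $x\in\Lambda$.
\end{proposition}

The proof compares $E(x)$ with an average of $E$ at a scale proportional to the depth of $x$.

\begin{lemma}\label{lem:kernel}
For large $\ell$ there is a function $\varphi_\ell$ supported in $B(0,\ell)$ such that $k_\ell=\Delta\varphi_\ell+\delta_0$ is a probability measure on $\{\ell/4\le|y|\le\ell\}$, invariant under the symmetries of the lattice. The first and second differences of $\varphi_\ell$ are $O((1+|y|)^{1-d})$ and $O((1+|y|)^{-d})$.
\end{lemma}

\begin{proof}
Let $\Psi$ be smooth and convex, with slope $-1$ up to $\Gamma(1/3)-\Gamma(1)$, and equal to zero from $\Gamma(1/2)-\Gamma(1)$ on. Put $\varphi_\ell=\ell^{2-d}\,\Psi\big(\ell^{d-2}(\ka-\Gamma(\ell))\big)$. By \eqref{eq:green}, $\varphi_\ell+\ka$ is constant on $B(0,0.3\ell)$, the function $\varphi_\ell$ vanishes outside $B(0,0.6\ell)$, and the bounds on differences hold. Away from the origin $\ka$ is harmonic, so $\Delta\varphi_\ell\ge0$ by convexity. Finally $\sum\Delta\varphi_\ell=0$.
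\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:error}]
Let $\lambda\ge3$ be minimal such that $\|E(x)\|_p\le C_0(K+1)+\lambda t(x)$ on $\Lambda$. It is finite, since $E$ depends on finitely many rotors. Put $M=4p^2+(\log\lambda)^9$.

Fix a large constant $t_0$. For $x\in\Lambda$ of depth $t\ge t_0$, let $\ell=t/4$ and $\mathcal A_xf=\sum_yk_\ell(y)f(x+y)$. For $t<t_0$, let $\mathcal A_xf$ be the average of $f$ over the neighbors of $x$.

\emph{One step.} We claim that
\begin{equation}\label{eq:step}
\|\mathcal A_xE-E(x)\|_p\le C\,t\min\big(1,(M/t)^{1/8}\big).
\end{equation}
For $t<t_0$ this holds because $\Delta E$ is bounded. For $t\ge t_0$, summation by parts gives
$$\mathcal A_xE-E(x)=-\langle\eta,\varphi_\ell(\cdot-x)\rangle,$$
which is always $O(t)$ by Lemma \ref{lem:kernel}. So we may assume $t\ge M$.

Tile $\Z^d$ by cubes of side $L=\lceil\sqrt\ell\,\rceil$. The tiles that meet $B(x,\ell+1)$, together with their outer boundaries, lie in $B(x,t/2)\subseteq\Lambda$. Let $\mathcal G$ be the event that these tiles are good and that $|w|\le\exp(L^{1/4})/d$ on $B(x,t/2)$.

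Assume $\mathcal G$, and let $Q$ be such a tile, not containing the origin. The function $w1_Q$ is the odometer of $Q$ whose source is $-1$ plus the number of entries from outside $Q$. This source is admissible. Hence both $\rho$ and $\tau_w$ are balanced on $Q$, and \eqref{eq:theta} gives $|\sum_Q\theta|\le CL^{d-1/4}$.

We now estimate $\langle\eta,\varphi_\ell(\cdot-x)\rangle$ on $\mathcal G$. Replacing it by $\sum_y\theta(y)\cdot\nabla\varphi_\ell(y-x)$ costs $O(\log\ell)$. The tile containing the origin and the tiles within distance $L$ of $x$ contribute $O(L)$. On each other tile we replace $\nabla\varphi_\ell$ by its value at one site, at a total cost of $O(L\log\ell)$. What remains is at most
$$CL^{-1/4}\sum_{|y|\le2\ell}(1+|y|)^{1-d}\le C\ell L^{-1/4}.$$
So $|\mathcal A_xE-E(x)|\le Ct^{7/8}$ on $\mathcal G$.

By \eqref{eq:V} and the definition of $\lambda$, we have $\|w(y)\|_p\le C((t+p)^{d+1}+\lambda t)$ on $B(x,t/2)$. Lemma \ref{lem:good} and Markov's inequality give
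$$\P(\mathcal G^c)^{1/p}\le Ct^d\exp(-L^{5/4}/p)+Ct^d\big((t+p)^{d+1}+\lambda t\big)\exp(-L^{1/4}).$$
Since $t\ge M$, we have $p\le L$ and $\lambda\le\exp(t^{1/9})$, while $L^{1/4}\ge ct^{1/8}$. The right side is therefore at most $Ct^{-1/8}$. Together with the bound $O(t)$, which holds on $\mathcal G^c$ as well, this proves \eqref{eq:step}.

\emph{A barrier.} Define an increasing concave function $f$ on $[0,\infty)$ by
$$f(0)=0,\qquad f'(\infty)=0,\qquad -f''(a)=a^{-1}\min\big(1,(M/a)^{1/8}\big).$$
Then $f(1)=\log M+9$, so $f(a)\le a(\log M+9)$ for $a\ge1$. Let $\psi(x)=f(t(x))$.

Let $y$ be a random step of $\mathcal A_x$, and let $Z=|x+y|-|x|$. We have $Z\ge y\cdot\hat x$, where $\hat x$ is the unit vector along $x$ (any unit vector if $x=0$). By the symmetries of the step, $Z$ has nonnegative mean, and $Z^2$ has mean at least $ct^2$. The depth of $x+y$ is $t-Z\in(1,2t]$, and $|f''|$ is decreasing. Taylor's formula thus gives
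$$\psi(x)-\mathcal A_x\psi\ge c\,t^2|f''(2t)|\ge c\,t\min\big(1,(M/t)^{1/8}\big).$$

By \eqref{eq:step} and Minkowski's inequality, for a large constant $C'$ the function $Y(x)=\|E(x)\|_p-C'\psi(x)$ satisfies $Y(x)<\mathcal A_xY$ on $\Lambda$. Its maximum over $\Lambda$ and its outer boundary is therefore attained on the outer boundary, where $Y\le C_0(K+1)$. This shows that
$$\lambda\le C\log M\le C(\log p+\log\log\lambda+1),$$
and so $\lambda\le C\log p$.
\end{proof}

\subsection{From odometers to shapes}\label{ss:shape}

The outer bound needs a deterministic fact: a small odometer dies out quickly. The first step below is the nondegeneracy argument for the obstacle problem \cite{Caf}, and the second is taken from \cite[Section 4.1]{LP17}.

\begin{lemma}\label{lem:extinct}
Let $a,m\ge1$. If $u\le m$ outside $B(0,a)$, then $A_n\subseteq B(0,a+C\sqrt m)$.
\end{lemma}

\begin{proof}
In this proof $v=u/q$, and $\eta$ is that of $u$. Let $\ell=\sqrt m$, and let $x\in A_n$ with $|x|\ge a+\ell+2$. The function
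$$z=\sum_{y\in B(x,\ell+1)}\sum_e\eta(y,e)\big(\ka(\cdot-y-e)-\ka(\cdot-y)\big)$$
is $O(\ell)$ on $B(x,\ell+1)$. By \eqref{eq:lin}, $Y=v+z-|\cdot-x|^2/q$ is harmonic on $A_n\cap B(x,\ell)$. At a site $y$ of the outer boundary of this set, either $v(y)=0$, or $|y-x|\ge\ell$ and then $v(y)\le m/q\le|y-x|^2/q$. In both cases $Y(y)\le C\ell$. The maximum principle gives $u(x)\le C\sqrt m$.

We have replaced $m$ by $C\sqrt m$, at the price of increasing $a$ by $\sqrt m+2$. We repeat this until $m$ is below a constant $m_0$. Each round at least halves $m$, so $a$ increases by $O(\sqrt m)$ in total.

Now let $u\le m_0$ outside $B(0,a)$, and let $x\in A_n$. Let $\mu_j$ be the number of sites of $A_n$ in $x+[-j,j]^d$, and suppose that $x+[-j-1,j+1]^d$ avoids $B(0,a)$. Each particle settled in the smaller cube entered it from an occupied site of the next layer, so $\mu_j\le m_0(\mu_{j+1}-\mu_j)$. By induction $(1+1/m_0)^j\le\mu_j\le(2j+1)^d$. Hence $j$ is bounded, and $|x|\le a+C$.
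\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forest}]
\emph{Inner bound.} Take $K=0$. On $\Lambda$ we have $\src w=n\delta_0-1\le\src u$, so $w\le u$ by Lemma \ref{lem:comp}. Let $a=r-|x|$ be larger than a suitable constant. If $x\notin A_n$, then $w(x)\le0$, and \eqref{eq:V} gives $|E(x)|\ge ca^2$. By Proposition \ref{prop:error},
$$\P(x\notin A_n)\le\Big(\frac{C\log p}{a}\Big)^p .$$
Choosing $p=e^{c'a}$ with $c'$ small gives (b).

Summing (b) over $x$, the expected size of $B(0,r)\setminus A_n$ is $O(r^{d-1})$. The ball contains $n+O(r^{d-1})$ sites and $|A_n|=n$, so the same bound holds for $A_n\setminus B(0,r)$. This is (c).

If $a\ge C\log\log n$, the bound in (b) is at most $n^{-3}$. By the Borel--Cantelli lemma, almost surely $B(0,r-C\log\log n)\subseteq A_n$ for all large $n$.

\emph{Outer bound.} Take $p=3\log n$ and $K=C_1\log p$, where $C_1$ is a large constant. By Proposition \ref{prop:error} and Markov's inequality, outside an event of probability $O(ne^{-p})=O(n^{-2})$ we have
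$$|E(x)|\le C\big(K+1+t(x)\log p\big)\quad\text{for all }x\in\Lambda,$$
where $C$ does not depend on $C_1$. Almost surely this holds for all large $n$, and we assume it.

Let $S=\{x:r\le|x|<r+1\}$. On $S$ we have $V\le C$ and $t\le K+2$, while $\Phi(s)\ge K^2/q$. So $w/q\le C-K^2/q+CK^2/C_1$ on $S$, and we fix $C_1$ large enough that $w\le-3q$ there. On all of $\Lambda$, \eqref{eq:V} gives
$$w/q\ge c(r-|x|)^2-CK\big|r-|x|\big|-CK^2\ge-CK^2 .$$
Thus $m=-\min_\Lambda w$ is at most $CK^2$.

Let $b$ be the maximum of $u$ outside $B(0,r)$, and let $b'$ be its maximum on $S$. We use Lemma \ref{lem:comp} twice, recalling that $\tau_u$ is acyclic on $\{u>0\}$.
\begin{itemize}
\item On $\{u>0,\ |x|\ge r+1\}$ we have $\src u=-1$. Compare $u$ with the constant equal to the least multiple of $q$ that is at least $b'$. This gives $b\le b'+q$.
\item On $\{u>0\}\cap\Lambda$ we have $\src u=\src w$. Compare $u$ with $w+k$, where $k$ is the least multiple of $q$ that is at least $\max(b,m)$. On the outer boundary of this set, either $u=0\le w+k$, or the site is outside $\Lambda$ and $u\le b\le k=w+k$. Hence $u\le w+k$ on $\Lambda$, and on $S$ this gives $b'\le\max(b,m)-2q$.
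\end{itemize}
Together they give $b\le\max(b,m)-q$, so $b<m\le CK^2$. By Lemma \ref{lem:extinct}, $A_n\subseteq B(0,r+CK)$. Since $K=O(\log\log n)$, this completes the proof of (a).
\end{proof}

\section{Conclusion}

The roundness of a rotor-router cluster depends on the initial rotors, and it does so through the displacements left by incomplete turns. Each scale of distance to the boundary can move the boundary by a bounded amount. A pump makes a positive proportion of the scales act together, which gives $\log n$. A random configuration contains pumps whose size is a power of $\log n$, which gives $\log\log n$. In the uniform forest, the scales larger than a power of $\log n$ have a bounded total effect, and nothing worse happens.

The table summarizes what we obtain, in every dimension $d\ge2$ and for every mechanism.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Initial rotors & Lower bound on $F_n$ & Upper bound on $F_n$\\
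\hline
Worst case & $c\log n$ (Theorem \ref{thm:worst}) & $C\log n$ \cite{LP17}\\
Uniform forest & $c\log\log n$ (Theorem \ref{thm:random}) & $C\log\log n$ (Theorem \ref{thm:forest})\\
Independent uniform & $c\log\log n$ (Theorem \ref{thm:random}) & $C\log n$ \cite{LP17}\\
\hline
\end{tabular}
\end{center}

One gap remains in the table, and we expect the lower bound to be the truth.

\begin{conjecture}
For independent uniform initial rotors, almost surely $F_n=O(\log\log n)$.
\end{conjecture}

\section{Further work}

Section \ref{s:forest} uses the law of the rotors only through Lemma \ref{lem:good}. For independent rotors the maps $T_\sigma$ no longer preserve the law, and another reason for cancellation is needed. The same difficulty arises for the randomized stacks of \cite{FL}. Finally, Theorem \ref{thm:worst} shows that a proof of bounded fluctuations for a particular configuration must use a property of it that can be destroyed on a set of density zero.

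\end{document}
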